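\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Condition}[thm]{Condition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\q}{/\!/}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\Hb}{\overline{\mathcal H}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak Z}
\newcommand{\Irr}{\mathbf{Irr}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}

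\begin{document}
\title[Geometric structure modulo $\ell$]{Geometric structure for the $\ell$-modular dual of a reductive $p$-adic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive $p$-adic group and let $\ell\ne p$ be a prime which is large in terms of the rank of $G$. We show that the irreducible smooth $\overline{\mathbb F}_\ell$-representations of $G$ are parametrized by a disjoint union of twisted extended quotients. The reductions of the corresponding tempered representations form a basis of the rational Grothendieck group. There is no hypothesis on $p$, and $\ell$ need not be banal. A numerical form of the result holds for all $\ell>h+1$, where $h$ is the Coxeter number. We deduce $\ell$-modular Langlands parametrizations for the unipotent representations of split groups and for all representations of $\mathrm{Sp}_{2n}$ and $\mathrm{SO}_{2n+1}$.
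\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a non-archimedean local field $F$, whose residue field has characteristic $p$ and cardinality $q$. A Bernstein component $\fs$ of the complex smooth dual of $G$ comes with a torus $T^\fs$ and a finite group $W^\fs$. Aubert, Baum, Plymen and Solleveld conjectured that the component is a twisted extended quotient:
\[
(T^\fs\q W^\fs)_\natural\simeq\Irr_\C(G)^\fs .
\]
They proved this in \cite{ABPS1} for the principal series of split groups with connected centre, for $p$ not too small. The general form \cite{ABPS2} of the bijection is a theorem of Solleveld \cite{Sol1}. The parameters used in \cite{ABPS1} do not involve $q$.

Now replace $\C$ by $k=\overline{\mathbb F}_\ell$, with $\ell\neq p$. Then $q$ becomes a root of unity. Bernstein components merge, cuspidal representations occur inside the principal series, and Hecke algebras of types no longer see all the irreducible representations. For general $G$, no parametrization of $\Irr_k(G)$ has been available.

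We show that the extended quotients survive. Identify $\C$ with $\overline\Q_\ell$, and call a representation or a Bernstein component \emph{$\ell$-rational} if it is fixed by the inertia group of $\Q_\ell$. If $\ell$ exceeds a constant depending only on the absolute rank of $G$, there is a bijection
\[
\bigsqcup_{\fs\ \ell\text{-rational}}(T^\fs_k\q W^\fs)_\natural\;\simeq\;\Irr_k(G),
\]
see Theorem \ref{thm:main}. Here $T^\fs_k$ is Bernstein's torus over $k$, embedded in the compact form of $T^\fs$ by Teichm\"uller lifts. Thus a point on the left labels a tempered representation. The bijection sends the point to a constituent of the reduction of that representation, and these reductions form a $\Q$-basis of the Grothendieck group over $k$. Nothing is assumed about $p$, about the ramification of $G$, or about the order of $q$ modulo $\ell$.

The constant is effective but large. Under the much weaker condition $\ell>h+1$, with $h$ the Coxeter number, we still obtain a bijection between $\Irr_k(G)$ and a canonical set of tempered representations. It is compatible with the action of the integral Bernstein centre, see Theorem \ref{thm:count}. Hence it respects depth, blocks and the semisimple parameters of Fargues and Scholze \cite{FaSc}.

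For example, let $G=\mathrm{GL}_2(F)$ and $q\equiv-1$ modulo $\ell\ge5$. Three irreducible $k$-representations have the infinitesimal character of the trivial one: $1$, the unramified quadratic character $\varepsilon$, and a cuspidal representation $\kappa$. The corresponding tempered representations are $\mathrm{St}$, $\mathrm{St}\otimes\varepsilon$ and the principal series with Satake parameter $(\sqrt{-1},-\sqrt{-1})$. Their reductions are $\kappa+\varepsilon$, $\kappa+1$ and $\kappa+1+\varepsilon$. For $\ell=3=h+1$ an $\ell$-rational supercuspidal representation also reduces to $\kappa$, and the count fails.

In Section \ref{sec:L} we translate the structure theorem into Langlands parameters. For split $G$, the irreducible unipotent $k$-representations correspond to the triples $(t,x,\rho)$ in which $t$ has finite order prime to $\ell$. For $\mathrm{Sp}_{2n}$ and $\mathrm{SO}_{2n+1}$, the whole of $\Irr_k(G)$ corresponds to the enhanced parameters for which the image of the Weil group is finite of order prime to $\ell$. We do not claim that the bijections are canonical, nor that our basis is a basis over $\Z$.

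The proof uses no types. We split the elliptic quotient of the Grothendieck group according to the $\ell$-parts of compact elements, and show that the splitting is compatible with infinitesimal characters modulo $\ell$ (Theorem \ref{thm:second}). This is a $p$-adic form of Brauer's second main theorem. The summand for the trivial $\ell$-part is the modular elliptic quotient. The inertia group moves every other summand, so a trace computation counts the modular representations, as in Brauer's permutation lemma. Linear independence then comes from a congruence modulo $\ell-1$ for the Euler--Poincar\'e pairing.

The $\ell$-modular dual of $\mathrm{GL}_n(F)$ was determined by Vign\'eras \cite{Vig1,Vig2}, and that of its inner forms by M\'inguez and S\'echerre \cite{MiSe}. Other work treats groups of small rank \cite{Kur}, banal primes \cite{DHKM2,Dro}, or the structure of the category for tame groups \cite{Lan,DaFi,Zhu}. Our model is the theorem of Geck and Hiss \cite{GeHi} on basic sets for finite reductive groups. Several tools are adapted from elsewhere. Lemma \ref{lem:selberg} is a version, for Brauer traces, of a theorem of Ciubotaru and He \cite{CiHe}, and it follows the idea of He's Newton decomposition \cite{He}. Brauer characters of $p$-adic groups appear in \cite{Dat2,Tsa}, and \cite{Dat2} contains the surjectivity of reduction for $\mathrm{GL}_n(F)$. Lemma \ref{lem:necklace} is the combinatorics of noncommutative Witt vectors \cite{Hes}. The class functions in Proposition \ref{prop:indep} are a case of a construction of Brou\'e and Puig \cite{BrPu}.

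\section{Extended quotients and Grothendieck groups}

\subsection{Notation}
Let $n$ be the absolute rank of $G$ and $W$ its absolute Weyl group. Let $h$ be the largest Coxeter number of a simple factor, with $h=1$ for tori. A quantity is \emph{bounded} if it is bounded by a function of $n$, and $\ell$ is \emph{large} if it exceeds a suitable function of $n$.

Put $K=\overline\Q_\ell\cong\C$ and $O=\overline\Z_\ell$. Let $\fo$ be the ring of integers of $\Q_\ell^{\rm ur}(\sqrt q)$. We write $[x]$ for the Teichm\"uller lift of $x\in k$. Limits in $K$ are $\ell$-adic, and \emph{$\ell'$-order} means finite order prime to $\ell$. The Brauer trace $\Br(x\mid\pi)$ of an endomorphism of finite rank of a $k$-vector space $\pi$ is the sum of the Teichm\"uller lifts of its eigenvalues.

The letter $U$ always denotes an open pro-$p$ subgroup. For a $\Z[1/p]$-algebra $R$ it gives an idempotent $e_U$ in the Hecke algebra $\cH_R$ of $G$. We write $\Theta_\pi(f)=\tr\pi(f)$.

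For a standard Levi subgroup $M$, let $i_M$ and $r_M$ be the normalized parabolic induction and restriction functors, and put $W(M)=N_G(M)/M$. Let $A_M$ be the maximal split central torus of $M$. We fix a uniformizer $\varpi$ and put
\[
\Lambda_M=\{x(\varpi):x\in X_*(A_M)\},\qquad \fa_M=X_*(A_M)\otimes\Q,\qquad\Lambda=\Lambda_G .
\]
Let $H_M:M\to\fa_M$ be the homomorphism with $H_M(x(\varpi))=x$, and $M^1$ its kernel. All the $\fa_M$ lie in the space $\fa$ of the minimal Levi subgroup. We give $\fa$ a rational Weyl-invariant inner product and let $\pr_M$ be the orthogonal projection onto $\fa_M$.

\subsection{Extended quotients}
Let $\fs=[M,\rho]_G$ be a Bernstein component over $K$. The torus $T^\fs$ consists of the classes of the unramified twists of $\rho$, and $W^\fs$ is its stabilizer in $W(M)$. The intertwining operators provide $2$-cocycles $\natural_t$ of the stabilizers $W^\fs_t$, and
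\[
(T^\fs\q W^\fs)_\natural=\{(t,\tau):t\in T^\fs,\ \tau\in\Irr\,K[W_t^\fs,\natural_t]\}\big/W^\fs .
\]
Each element of $T^\fs$ is uniquely the twist of a unitary element, its unitary part, by a positive unramified character.

\begin{thm}\label{thm:sol}
\textup{(\cite[Theorems B and D]{Sol1}; for (2) see also \cite[\S 8]{Hei}.)}
\begin{enumerate}
\item There is a bijection $\mu^\fs:(T^\fs\q W^\fs)_\natural\to\Irr_K(G)^\fs$. For unitary $t$, it maps the fibre over $W^\fs t$ onto the set of tempered representations whose cuspidal support has unitary part in $W^\fs t$.
\item If one of these is square-integrable modulo the centre, then the fixed space of $W^\fs_t$ in $\fa_M$ is $\fa_G$.
\end{enumerate}
\end{thm}

Let $T^\fs_k$ be the set of $t\in T^\fs$ on which $\Lambda_M$ acts by a character of $\ell'$-order, and let $(T_k^\fs\q W^\fs)_\natural$ be the part of the extended quotient above it. If $\ell$ does not divide $[M:M^1\Lambda_M]$, then $T^\fs_k$ is a single orbit of the torus $\Hom(M/M^1,k^\times)$, which acts through Teichm\"uller lifts with finite stabilizers.

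\subsection{Grothendieck groups}
For $R=K$ or $k$, let $\cR_R(G)$ be the $K$-vector space with basis $\Irr_R(G)$. A class is \emph{induced} if it lies in $\sum_{M\ne G}i_M\cR_R(M)$. The \emph{elliptic quotient} $E_R(G)$ is $\cR_R(G)$ modulo induced classes. For admissibility, the geometric lemma and reduction modulo $\ell$ we refer to \cite[Chapter II]{Vig1}. We also use the following results.

\smallskip
(R1) \cite{DHKM1} Let $\fz=\fz_G$ be the centre of the category of smooth $\fo G$-modules. Each $e_U\cH_\fo e_U$ is a finite $\fz$-module. The functor $r_M$ is a right adjoint and preserves admissibility. There is a homomorphism $\fz_G\to\fz_M$ compatible with $i_M$ and $r_M$. Moreover $\fz$ contains the depth projectors \cite[Appendix]{Dat1}.

\smallskip
(R2) \cite{BDK} In $\cR_K(G)$ we have $i_M(\tau)=i_{wM}(w\tau)$ whenever $M$ and $wM$ are standard. There are $c_M\in\Q$, with $c_G=1$, such that
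\[
A=\sum\nolimits_M c_M\,i_Mr_M
\]
kills the induced classes in $\cR_K(G)$. Up to unramified twists, a Bernstein component contains only finitely many irreducible representations with nonzero image in $E_K(G)$.

\smallskip
(R3) \cite{Kaz,HeLe} If $\Theta_\pi(f)=0$ for all $\pi\in\Irr_K(G)$, then $f$ is a sum of functions $f'-xf'x^{-1}$ with $x\in G$.

\smallskip
We fix a common denominator $c$ of the $c_M$. The ring $\fz$ acts on $\pi\in\Irr_K(G)$ by a character $\theta_\pi$. By (R1), $\pi$ is integral if and only if $\theta_\pi(\fz)\subset O$. Reduction of integral classes modulo $\ell$ is denoted $d$. It commutes with $i_M$ and $r_M$.

Let $\fm:\fz\to k$ be a homomorphism of $\fo$-algebras. Let $\Irr_k(G)_\fm$ be the set of representations on which $\fz$ acts by $\fm$. It is finite by (R1), and we call its span $\cR_k(G)_\fm$. Let $\cR_K(G)_\fm$ be the span of the integral $\pi$ such that $\theta_\pi$ reduces to $\fm$ and $\Lambda$ acts by a character of $\ell'$-order. That character is determined by $\fm$, because $\Lambda$ maps to $\fz$. The images of these spaces in the elliptic quotients are denoted $E_R(G)_\fm$. They have finite dimension by (R1) and (R2). An induced class $v\in\cR_K(G)_\fm$ equals $v-Av$, so $dv$ is induced. Thus $d$ gives a map $E_K(G)_\fm\to E_k(G)_\fm$.

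\section{Powers in the Hecke algebra}

In this section and the next, $\ell$ is any prime different from $p$.

\subsection{Adapted subgroups}
Let $G^c$ be the set of elements that are compact modulo $\Lambda$. It is open and closed. An \emph{$\ell$-element} is a $g\in G$ whose image in $G/\Lambda$ has $\ell$-power order. Every $\gamma\in G^c$ can be written as $gu$, with $g$ and $u$ in the closure of $\langle\gamma\rangle\Lambda$, where $g$ is an $\ell$-element and $u\Lambda$ has pro-order prime to $\ell$. We call $g\Lambda$ the $\ell$-part of $\gamma$.

The \emph{section} $S(g)$ is the set of $\gamma\in G^c$ whose $\ell$-part is conjugate to $g\Lambda$. If $\gamma\in G^c$ normalizes $U$, then by Sylow's theorem the $\ell$-parts of the elements of $\gamma U$ are $U$-conjugate. Hence sections are open and closed.

Any $\gamma\in G$ has a Newton cocharacter $\nu_\gamma$. This is the fractional cocharacter over $F$ which, in each algebraic representation, has weight $r$ on the part where the eigenvalues of $\gamma$ have valuation $r$. It defines opposite parabolic subgroups $M_\gamma V_\gamma^\pm$, where $\gamma$ contracts $V_\gamma^+$. The element $\gamma$ is compact modulo the centre of $M_\gamma$, and $H_{M_\gamma}(\gamma)=\nu_\gamma$. It lies in $G^c$ exactly when $\nu_\gamma$ is central.

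We say that $U$ is \emph{adapted} to $\gamma$ if $U=U^-U^0U^+$, with $U^0=U\cap M_\gamma$ and $U^\pm=U\cap V^\pm_\gamma$, and
\[
\gamma U^0\gamma^{-1}=U^0,\qquad\gamma U^+\gamma^{-1}\subset U^+,\qquad\gamma^{-1}U^-\gamma\subset U^- .
\]
For $\gamma\in G^c$ this just says that $\gamma$ normalizes $U$.

\begin{lem}\label{lem:adapted}
\begin{enumerate}
\item Let $U$ be adapted to $\gamma$ and put $\Phi=e_U\gamma e_U$. Then $\Phi^j=e_U\gamma^je_U$ for $j\ge1$. For every smooth $\fo G$-module $\pi$, projection to the $V_\gamma^+$-coinvariants gives an isomorphism $\pi^U[\Phi^{-1}]\to(\pi_{V_\gamma^+})^{U^0}$, under which $\Phi$ becomes $\gamma$.
\item Let $g$ be an $\ell$-element commuting with $\gamma$. There are a neighbourhood $\Omega$ of $\gamma$ and arbitrarily small $U$, normalized by $g$ and adapted to every element of $\Omega$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This is Casselman's computation \cite{Cas}. On $\pi^U$ we have $\Phi^j=e_{U^+}\gamma^j=\gamma^je_{\gamma^{-j}U^+\gamma^j}$. So the projection intertwines $\Phi$ with $\gamma$, and its kernel is the $\Phi$-torsion. If $v\in\pi^{U^0}$, then $\gamma^jv$ is fixed by $U^-$ for large $j$, and then $e_U\gamma^jv$ and $\gamma^jv$ have the same projection.

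(2) The commuting elements $\gamma,g\in M_\gamma$ are compact modulo its centre. So there is a point $x$ in the extended building of $M_\gamma$ whose image in the reduced building they both fix. The Moy--Prasad groups $U_r=G_{x,r}$, for $r\geq1$, are normalized by $g$ and by $U_1$. They are adapted to every element of $\gamma U_1^0$, as such an element has Newton cocharacter $\nu_\gamma$ and translates $x$ along it. The map
\[
U_1^-\times U_1^+\times\gamma U_1^0\to G,\qquad(u,u',m)\mapsto uu'm(uu')^{-1}
\]
has invertible differential at $(1,1,\gamma)$, because $1-\mathrm{Ad}\,\gamma$ is invertible on the Lie algebras of $V^\pm_\gamma$. Take for $\Omega$ a neighbourhood of $\gamma$ inside its image.
\end{proof}

Suppose that $\gamma\notin G^c$, that $U$ is adapted to $\gamma$, and that $g$ is an $\ell$-element which commutes with $\gamma$ and normalizes $U$. Taking powers and using (1), we see that
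\begin{equation}\label{eq:noncompact}
gU\gamma^jU\cap G^c=\emptyset\qquad(j\geq1).
\end{equation}

Let $X$ be a finite set. A monomial $X\times X$ matrix $\hat g$ with entries in $G$ is \emph{of type $g$} if some $\hat g^{\ell^e}$ is a scalar in $\Lambda$ and each entry $g_x$ that lies on the diagonal is conjugate to $g$. Let $\cB(\hat g)$ be the ring of $X\times X$ matrices over $\cH_\fo$ that commute with $\hat g$. We write $\Tr$ for the sum of the diagonal entries.

\begin{lem}\label{lem:generators}
Each element of $\cB(\hat g)$ is a finite sum of elements of $\cB(\hat g)$ of the following kinds.
\begin{itemize}
\item[(I)] Matrices with one nonzero entry $a\,e_U\gamma e_U$, in a position $(x,x)$ with $x$ fixed by $\hat g$. Here $a\in\fo$, $U$ is adapted to $\gamma$, and $g_x$ commutes with $\gamma$ and normalizes $U$.
\item[(II)] Matrices of square zero.
\item[(III)] Sums $\sum_{i=0}^{\ell-1}\hat g^iy\hat g^{-i}$, where $y$ commutes with $\hat g^\ell$.
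\end{itemize}
The summands can be taken with support inside that of the given element. If $\hat g=1$, kind \textup{(III)} is not needed, and if moreover $|X|=1$, neither is kind \textup{(II)}.
\end{lem}
\begin{proof}
Regard matrices as functions on $X\times G\times X$. An entry in position $(x,x')$, with $x\ne x'$ both fixed by $\hat g$, is of kind (II).

Let $f$ be the entry at $(x,x)$, with $x$ fixed. Cover $Z_G(g_x)\cap\operatorname{supp}f$ by finitely many sets $\Omega$ as in Lemma \ref{lem:adapted}(2). For the first of them choose $U$ so small that $f$ is $U$-biinvariant, and remove from $f$ its restrictions to the double cosets that meet $\Omega\cap Z_G(g_x)$. These are of kind (I). Repeat this for the other sets $\Omega$.

What remains is an invariant function whose support $Y$ is compact, open and without fixed points for $\hat g$. As $\hat g$ acts through a cyclic $\ell$-group, there is a continuous map $Y\to\Z/\ell$ under which $\hat g$ becomes addition of $1$. Such a map exists near each orbit, and one patches along a partition into invariant open sets. The restriction $y$ of our function to the fibre over $0$ exhibits it as being of kind (III).
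\end{proof}

\subsection{Power traces}
Let $\cB$ be a ring. A \emph{power trace} on $\cB$ is a sequence of functions $\beta_j:\cB\to O$, $j\geq0$, such that
\begin{equation}\label{eq:necklace}
\beta_j(x_1+\dots+x_r)\equiv\sum_{e=0}^j\ell^e\sum_w\beta_{j-e}\big(w(x_1,\dots,x_r)\big)\pmod{\ell^{j+1}} .
\end{equation}
Here $w$ runs over fixed representatives, up to rotation, of the aperiodic words of length $\ell^e$ in $r$ letters. We need two examples.

If $D:\cB\to O$ is additive and $D(xy)=D(yx)$, then $\beta_j(x)=D(x^{\ell^j})$ satisfies \eqref{eq:necklace} with equality.

If $\cB$ acts on a $k$-vector space $\pi$ by operators of finite rank, then $\beta_j(x)=\Br(x^{\ell^j}\mid\pi)$ is a power trace. Indeed, let $x$ be a matrix over $k$ and $\tilde x$ a lift to $\Z_\ell^{\rm ur}$. The first example, applied to $\tilde x+\ell y$, shows that $\tr(\tilde x^{\ell^j})$ modulo $\ell^{j+1}$ does not depend on the lift. A triangular lift with Teichm\"uller diagonal shows that it is $\Br(x^{\ell^j})$. So \eqref{eq:necklace} follows from the first example, applied to lifts of the $x_i$.

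\begin{lem}\label{lem:necklace}
Suppose that every element of $\cB$ is a finite sum of elements of a subset $\mathcal X$. Given $b\in\cB$ and $s\geq1$, there are finitely many $x_i\in\mathcal X$ and integers $0\le e_i<s$ such that
\[
\beta_j(b)\equiv\sum\nolimits_i\ell^{e_i}\beta_{j-e_i}(x_i)\pmod{\ell^s}
\]
for all power traces $\beta$ and all $j\geq s$.
\end{lem}
\begin{proof}
Write $b$ as a sum of elements of $\mathcal X$ and use \eqref{eq:necklace}. The terms with $e=0$ have the required form, and those with $e\ge s$ vanish modulo $\ell^s$. To the others apply induction, with $s-e$ in place of $s$.
\end{proof}

\subsection{Parabolic functors}

\begin{lem}\label{lem:transfer}
Let $g$ be an $\ell$-element normalizing $U$, and let $b\in e_U\cH_\fo e_U$ commute with $g$. For each standard Levi subgroup $M$ there are a matrix $\hat g_M$ of type $g$ and an element $b_M\in\cB(\hat g_M)$ such that
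\[
\Theta_{i_Mr_M\pi}(gb^N)=\Theta_\pi\big(\Tr(\hat g_Mb_M^N)\big)\qquad(\pi\in\Irr_K(G),\ N\geq1).
\]
If $g=1$, then $\hat g_M=1$ and $\Br(b^N\mid i_Mr_M\pi)=\Br(b_M^N\mid\pi^X)$ for all $\pi\in\Irr_k(G)$, where $X$ is the index set of $b_M$.
\end{lem}
\begin{proof}
Let $P=MV$ be the standard parabolic subgroup and $X=P\backslash G/U$. Consider an orbit of $g$ on $X$, of length $r$, and a representative $x$ of one of its members. Then $x^{-1}Px$ meets $g^rU$. The $\ell$-part of an element of this intersection is $U$-conjugate to $g^r\Lambda$. So, changing $x$ within $xU$, we may assume that $m=xg^rx^{-1}$ lies in $P$. An $\ell$-element of $P$ is $V$-conjugate into $M$, since $V$ is filtered by uniquely $\ell$-divisible groups. Changing $x$ within $Vx$, we get $m\in M$. We represent the orbit by $x,xg,\dots,xg^{r-1}$.

Evaluation at these representatives gives $(i_M\tau)^U=\bigoplus_{x\in X}\tau^{U_x}$, where $U_x$ is the image in $M$ of $P\cap xUx^{-1}$. On each orbit $g$ acts by the cyclic matrix with entries $1,\dots,1,m$. Together these form a matrix $\hat g_M$ of type $g$.

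Choose $y\in\Lambda_M$ with $M_yV_y^+=P$. For each orbit, Lemma \ref{lem:adapted}(2) gives a group $U'=U'_x$ adapted to $y$ and normalized by $m$, with $U'^0\subset U_x$. Put $\Phi=e_{U'}ye_{U'}$. By (R1) and Lemma \ref{lem:adapted}(1), the functor $\pi\mapsto\pi^{U'}[\Phi^{-1}]$ on smooth $\fo G$-modules commutes with products. Hence the $\Phi$-torsion in $\pi^{U'}$ is killed by a power $\Phi^j$ independent of $\pi$. Considering the element $(\Phi^{-i}v)_{i\geq0}$ of a countable product, we also see that $\pi^{U'}\to\pi^{U'}[\Phi^{-1}]$ is onto. This gives Bernstein's stabilization:
\[
\pi^{U'}=\ker\Phi^j\oplus\operatorname{im}\Phi^j,\qquad\operatorname{im}\Phi^j\cong(r_M\pi)^{U'^0}.
\]
The decomposition commutes with $m$, and so does $e_{U_x}$. Therefore the functor $\pi\mapsto(i_Mr_M\pi)^U$, with its action of $g$, is a direct summand of $\pi\mapsto\bigoplus_x\pi^{U'_x}$ with its action of $\hat g_M$. Extend $b$ by zero on the complement. By Yoneda's lemma this endomorphism is a matrix $b_M$ over $\cH_\fo$, and it commutes with $\hat g_M$.
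\end{proof}

Let $U$ be adapted to $\gamma$. For $\pi\in\Irr_R(G)$ let $\lambda_{\gamma,U}(\pi)$ be the trace of $e_U\gamma e_U$ if $R=K$, and its Brauer trace if $R=k$. Put $Q=K$ in the first case and $Q=O/\ell^s$ in the second.

\begin{lem}\label{lem:selberg}
Let $\lambda$ be a $Q$-linear combination of functionals $\lambda_{\gamma,U}$ which vanishes on all $i_M\tau$ with $M\neq G$. Then the sum of its terms with $\gamma\notin G^c$ vanishes identically.
\end{lem}
\begin{proof}
After conjugation we may assume that each $\nu_\gamma$ is a dominant element of $\fa$. By Lemma \ref{lem:adapted}(1),
\[
\lambda=\sum\nolimits_\nu\kappa_\nu\circ r_{M_\nu},
\]
where $M_\nu$ is the centralizer of $\nu$, and $\kappa_\nu(\tau)$ is a combination of traces, or Brauer traces, of elements $\gamma$ with $\nu_\gamma=\nu$ on spaces $\tau^{U^0}$.

Let $z\in\Hom(\fa,R^\times)$. In formulas with values in $Q$ we identify $z$ with its Teichm\"uller lift when $R=k$. For a standard Levi subgroup $L\subset M_\nu$ we have
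\begin{equation}\label{eq:homog}
\kappa_\nu\big(i_L^{M_\nu}(\tau\otimes zH_L)\big)=z(\nu)\,\kappa_\nu\big(i_L^{M_\nu}\tau\big).
\end{equation}
Indeed, $H_L$ and $H_{M_\nu}$ agree on the elements of $L$ that are compact modulo the centre of $M_\nu$. By Mackey's formula, $i_L^{M_\nu}(\tau\otimes zH_L)$ and $(i_L^{M_\nu}\tau)\otimes zH_{M_\nu}$ therefore have isomorphic restrictions to $\langle\gamma\rangle U^0$.

Suppose that $\kappa_\nu\neq0$ for some noncentral $\nu$. Take such a $\nu$ of maximal length and put $M=M_\nu$. By the geometric lemma and \eqref{eq:homog}, the function $z\mapsto\lambda(i_M(\tau\otimes zH_M))$ is a combination of the characters $z\mapsto z(\pr_Mw^{-1}\nu')$. Here $\kappa_{\nu'}\ne0$ and $w$ runs over double cosets in the relative Weyl group. If $\pr_Mw^{-1}\nu'=\nu$, then $\nu'$ is noncentral, and maximality gives $w^{-1}\nu'=\nu$. By dominance $\nu'=\nu$ and the double coset is trivial. So the coefficient of $z(\nu)$ is $\kappa_\nu(\tau)$.

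The difference of any two distinct such characters is a unit of $Q$ at some $z$, so they are linearly independent over $Q$. Hence $\kappa_\nu(\tau)=0$ for all $\tau$, a contradiction.
\end{proof}

\section{Sections and the elliptic quotient}

\subsection{Cuspidal functions}
Fix a character $\omega$ of $\Lambda$ of $\ell'$-order. Let $\Hb$ be the quotient of $\cH_K$ by the common kernel of the $\Theta_\pi$, for the irreducible $\pi$ on which $\Lambda$ acts by $\omega$.

This kernel is spanned by the functions $f-xfx^{-1}$ and $yf-\omega(y)f$, with $x\in G$ and $y\in\Lambda$. To see this, use the second family and twists by characters of $G/G^1\Lambda$ to reduce to a function supported on one coset of $G^1$. Every irreducible representation has an unramified twist on which $\Lambda$ acts by $\omega$, so (R3) applies. It follows that multiplication by the characteristic function $1_S$ of a section is defined on $\Hb$.

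Let $\cC\subset\Hb$ be the annihilator of the induced classes. For $f\in\cH_K$, Lemma \ref{lem:transfer} with $g=1$ and $N=1$ gives a function $A^*f$ such that
\[
\Theta_\pi(A^*f)=\Theta_{A\pi}(f)\qquad\text{for all }\pi\in\Irr_K(G),
\]
with $cA^*f\in\cH_\fo$ if $f\in\cH_\fo$. Thus $A^*$ induces a projection of $\Hb$ onto $\cC$. By Lemmas \ref{lem:generators} and \ref{lem:selberg},
\begin{equation}\label{eq:compact}
f=1_{G^c}f=\sum\nolimits_S1_Sf\qquad(f\in\cC).
\end{equation}

Let $\Lambda$ act on $\pi$ by $\omega$. An element $\gamma\in G^c$ that normalizes $U$ has finite order on $\pi^U$. By Lemma \ref{lem:generators}, each distribution $1_S\Theta_\pi$ therefore maps $\cH_\fo$ into $O$.

\begin{lem}\label{lem:integral}
If $\Lambda$ acts on $\pi\in\Irr_K(G)$ by $\omega$ and $\pi$ has nonzero image in $E_K(G)$, then $\pi$ is integral. Moreover $\cC=\bigoplus_\fm\cC_\fm$, where $\fm$ runs over the characters compatible with $\omega$ and $\cC_\fm$ is the dual of $E_K(G)_\fm$.
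\end{lem}
\begin{proof}
By \eqref{eq:compact}, $\Theta_{A\pi}(\cH_\fo)\subset c^{-1}O$. This distribution is nonzero, and $\Theta_{A\pi}(z^jf)=\theta_\pi(z)^j\Theta_{A\pi}(f)$ for $z\in\fz$. Hence $\theta_\pi(z)\in O$.

By (R2), an element of $\cC$ is nonzero on only finitely many irreducible representations. Linear independence of characters shows that $\cC$ maps onto the dual of each finite sum of spaces $E_K(G)_\fm$. Finally, the action of $\fz\otimes K$ separates the finitely many characters $\theta_\pi$ involved in an element of $\cC$.
\end{proof}

For $g$ and $b$ as in Lemma \ref{lem:transfer} we put
\[
f_N(g,b)=\sum\nolimits_Mc_M\Tr(\hat g_Mb_M^N).
\]
Its class in $\Hb$ is $A^*(gb^N)$. From now on $N$ runs over powers of $\ell$.

\begin{prop}\label{prop:limit}
Let $\Lambda$ act on $\pi\in\Irr_K(G)$ by $\omega$, and let $S\ne S(g)$ be a section. Then $\Theta_\pi(1_Sf_N(g,b))\to0$ as $N\to\infty$.
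\end{prop}
\begin{proof}
Let $\hat g$ be of type $g$ and put $D(x)=\Theta_\pi(1_S\Tr(\hat gx))$. This is an $O$-valued trace on $\cB(\hat g)$. It suffices to show that $D(x^N)\to0$ for all $x\in\cB(\hat g)$. By Lemma \ref{lem:necklace} we may assume that $x$ is of one of the kinds in Lemma \ref{lem:generators}. Kind (II) is trivial.

For kind (I), $\Tr(\hat gx^N)$ is supported on $g_xU\gamma^NU$. If $\gamma\notin G^c$, this set misses $S$ by \eqref{eq:noncompact}. If $\gamma\in G^c$, then $\gamma^N\in S(1)$ for large $N$, and the set lies in $S(g)$.

For kind (III), put $y_i=\hat g^iy\hat g^{-i}$ for $i\in\Z/\ell$. Then $D(x^N)$ is the sum of the terms $D(y_{i_1}\cdots y_{i_N})\in O$. These are invariant under
\[
(i_1,\dots,i_N)\mapsto(i_2,\dots,i_N,i_1+1).
\]
This permutation has order $\ell N$ and its $N$th power has no fixed points. So all its orbits have length $\ell N$, and $D(x^N)\in\ell NO$.
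\end{proof}

Put $\cC_{\fm,S}=\cC_\fm\cap1_S\Hb$.

\begin{thm}\label{thm:second}
We have $A^*(1_S\Hb)=\bigoplus_\fm\cC_{\fm,S}$ for every section $S$, and $\cC_\fm=\bigoplus_S\cC_{\fm,S}$ for every $\fm$.
\end{thm}
\begin{proof}
The space $1_S\Hb$ is spanned by functions $f=\gamma e_U$, with $\gamma\in S$ normalizing $U$. Write $\gamma=gu$ as before. Let $z\in\fz$ and put $b=zue_U$. Take $N=\ell^{j!}$ with $j\to\infty$. Then $u^Ne_U$ eventually acts as $ue_U$ in all representations under consideration, and $\theta_\pi(z)^N\to[\fm(z)]$ if $\theta_\pi$ reduces to $\fm$. Hence, inside a finite-dimensional subspace of $\cC$,
\begin{equation}\label{eq:teich}
f_N(g,b)\longrightarrow\sum\nolimits_\fm[\fm(z)]\,(A^*f)_\fm .
\end{equation}
By Proposition \ref{prop:limit}, the limit is killed by $1_{S'}$ for every $S'\neq S$. The functions $z\mapsto[\fm(z)]$ are distinct characters of the multiplicative monoid $\fz$, so they are linearly independent. Therefore $1_{S'}(A^*f)_\fm=0$ for each $\fm$, and $(A^*f)_\fm\in\cC_{\fm,S}$ by \eqref{eq:compact}.

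This proves the first assertion, as $A^*$ is the identity on $\cC$. The second follows from $f=\sum_SA^*(1_Sf)$ for $f\in\cC$.
\end{proof}

Dually we obtain
\begin{equation}\label{eq:sections}
E_K(G)_\fm=\bigoplus\nolimits_SE_K(G)_{\fm,S}.
\end{equation}
The class of $v$ lies in $E_K(G)_{\fm,S}$ if and only if $\Theta_{Av}$ vanishes on all sections other than $S$.

\subsection{The trivial section}
Let $\pi$ be an irreducible $k$-representation on which $\Lambda$ acts by the reduction of $\omega$. Each $\gamma\in S(1)$ lies in an open subgroup $J=\langle\gamma\rangle U\Lambda$ contained in $S(1)$. This group acts on $\pi$ through a profinite group of pro-order prime to $\ell$, so $\pi|_J$ lifts uniquely to $K$. The characters of these lifts agree on overlaps. Extending them by zero outside $S(1)$, we get an invariant distribution $B_\pi$, compare \cite{Tsa}. It satisfies
\[
B_\pi(\gamma e_U)=\Br(\gamma e_U\mid\pi)\qquad(\gamma\in S(1)\text{ normalizing }U).
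\]
Thus $B_\pi(\cH_\fo)\subset O$, and $B_\pi$ factors through $\Hb$. We extend $\pi\mapsto B_\pi$ linearly. For $v\in\cR_K(G)_\fm$ we have $B_{dv}=1_{S(1)}\Theta_v$.

\begin{prop}\label{prop:brauer}
Assume that $A$ kills the induced classes in $\cR_k(G)$. Then for $\pi$ as above and $b\in e_U\cH_\fo e_U$,
\[
\Br(b^N\mid A\pi)-B_\pi(f_N(1,b))\longrightarrow0\qquad(N\to\infty).
\]
\end{prop}
\begin{proof}
Fix $s\ge 1$. Apply Lemma \ref{lem:necklace} to each $b_M$, with the generators of Lemma \ref{lem:generators}. For large $N=\ell^j$ those of kind (II) contribute nothing. We obtain integers $n_i$ and $N_i=\ell^{j-e_i}$, and elements $a_ie_{U_i}\gamma_ie_{U_i}$ of kind (I), such that modulo $\ell^s$
\begin{align}
c\Br(b^N\mid A\pi')&\equiv\sum\nolimits_in_i[\bar a_i]^{N_i}\Br(e_{U_i}\gamma_i^{N_i}e_{U_i}\mid\pi'),\label{eq:br1}\\
c\,B_\pi(f_N(1,b))&\equiv\sum\nolimits_in_ia_i^{N_i}B_\pi(e_{U_i}\gamma_i^{N_i}e_{U_i}).\label{eq:br2}
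\end{align}
The congruence \eqref{eq:br1} holds for all $k$-representations $\pi'$ of finite length at once, and its left side vanishes when $\pi'$ is induced. By Lemma \ref{lem:selberg} we may omit its terms with $\gamma_i\notin G^c$. The corresponding terms of \eqref{eq:br2} vanish by \eqref{eq:noncompact}.

In the remaining terms $\gamma_i^{N_i}\in S(1)$ and $a_i^{N_i}\equiv[\bar a_i]^{N_i}$ for large $N$. So the two right sides are then congruent modulo $\ell^s$.
\end{proof}

\begin{prop}\label{prop:trivial}
The map $d:\cR_K(G)_\fm\to\cR_k(G)_\fm$ is surjective. The kernel of $d:E_K(G)_\fm\to E_k(G)_\fm$ is $\bigoplus_{S\neq S(1)}E_K(G)_{\fm,S}$.
\end{prop}
\begin{proof}
By induction we may assume the result for proper Levi subgroups. Then each induced class in $\cR_k(G)_\fm$ is the reduction of an induced class in $\cR_K(G)_\fm$. So $A$ kills it, and Proposition \ref{prop:brauer} applies.

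Let $v\in\cR_k(G)_\fm$. Take $f=ue_U$ with $u\in S(1)$ normalizing $U$, and $b=zf$ with $z\in\fz$. Proposition \ref{prop:brauer} and \eqref{eq:teich} give
\[
[\fm(z)]\,B_{Av}(f)=\sum\nolimits_{\fm'}[\fm'(z)]\,B_v\big((A^*f)_{\fm'}\big).
\]
By linearity this holds for all $f\in1_{S(1)}\Hb$. With Theorem \ref{thm:second} it shows that $B_v=B_{Av}$ on $\cC$, and that $B_v$ vanishes on $\cC_{\fm'}$ for $\fm'\ne\fm$. So $B_v|_\cC$ is an element $\beta(v)$ of $E_K(G)_{\fm,S(1)}$, and $\beta(v)=0$ if $v$ is induced.

Conversely, let $\beta(v)=0$. Since $f_N(1,b)\in\cC$, we have $\Br(b^N\mid Av)\to0$ for all $b$. We can choose $b$ to act as an idempotent of rank one on a given irreducible constituent of $Av$, and as zero on the others. Hence $Av=0$, and $v=v-Av$ is induced.

For $v'\in\cR_K(G)_\fm$, the element $\beta(dv')$ is the $S(1)$-component of the class of $v'$. This identifies the kernel. Given $v$, choose $v'$ with class $\beta(v)$. Then $v-dv'$ is induced, so $v$ lies in the image of $d$.
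\end{proof}

\section{Comparison of tempered and modular representations}

From now on we impose the following.

\begin{Condition}\label{cond}
The prime $\ell\neq p$ satisfies $\ell>h+1$.
\end{Condition}

The degrees of $W$ are at most $h$, so $\ell$ does not divide $|W|$. The condition passes to Levi subgroups.

Let $I=\mathrm{Gal}(K/\Q_\ell^{\rm ur})$. As $\ell$ is odd, $I$ fixes $\fo$. It acts on $\Irr_K(G)$, and we extend this action $K$-linearly to $\cR_K(G)$. It commutes with $i_M$ and $r_M$ and preserves $\cR_K(G)_\fm$, and $d\sigma=d$ for $\sigma\in I$. Let $a(\sigma)\in\Z_\ell^\times$ be the cyclotomic character. We call $\sigma$ \emph{generic} if $a(\sigma)$ has order greater than $h$ modulo $\ell$. We fix $\sigma_0$ such that $a(\sigma_0)$ generates $\Z_\ell^\times$ topologically. It is generic.

\begin{lem}\label{lem:moved}
Let $a$ be an integer of order greater than $h$ modulo $\ell$. Let $g$ be an $\ell$-element of a Levi subgroup $M$, relative to $\Lambda_M$. If $ygy^{-1}\in g^a\Lambda_M$ for some $y\in N_G(M)$, then $g\in\Lambda_M$.
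\end{lem}
\begin{proof}
The eigenvalues of an element of $W$ are roots of unity whose orders divide degrees of $W$ \cite[Theorem 3.4]{Spr}. So none of them reduces to $a$ modulo $\ell$.

The action of $y$ on $\fa_M$ is the restriction of an element of $W$. Hence $y-a$ is invertible on $(M/M^1)\otimes\Z_\ell$, and therefore on the $\ell$-part of the finite group $M/M^1\Lambda_M$. Thus $g\in M^1\Lambda_M$, and we may assume $g\in M^1$. Then $g$ has $\ell$-power order and $ygy^{-1}=g^a$.

If $g\neq1$, some power of $g$ has order $\ell$. It lies in a maximal torus $T$ over $\overline F$ and is $W$-conjugate to its $a$th power. So an element of $W$ has the eigenvalue $a$ on $X_*(T)\otimes\mathbb F_\ell$, which is impossible.
\end{proof}

\begin{defn}
Let $\cT(G)$ be the set of irreducible summands of the representations $i_L\delta$, where $\delta\in\Irr_K(L)$ is square-integrable modulo the centre and $\Lambda_L$ acts on it by a character of $\ell'$-order.
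\end{defn}

Such a $\delta$ is nonzero in $E_K(L)$, so it is integral by Lemma \ref{lem:integral}. Hence $\cT(G)$ is the disjoint union of the sets $\cT(G)_\fm=\cT(G)\cap\cR_K(G)_\fm$. Kazhdan, Solleveld and Varshavsky \cite{KSV} proved that automorphisms of $\C$ preserve essential square-integrability. So $I$ permutes each $\cT(G)_\fm$. Its fixed points are the $\ell$-rational elements.

For a Levi subgroup $M$, let $E_R(M)_\fm$ be the sum of the $E_R(M)_{\fm'}$ over the characters $\fm'$ of $\fz_M$ that lie over $\fm$. This sum is finite, since each relevant $\fm'$ occurs in $r_M\pi$ for some $\pi\in\Irr_k(G)_\fm$.

\begin{lem}\label{lem:filtration}
The set $\cT(G)_\fm$ spans $E_K(G)_\fm$. The spaces $K[\cT(G)_\fm]$ and $\cR_k(G)_\fm$ have finite filtrations, compatible with $I$ and $d$, whose associated graded spaces are
\[
\bigoplus\nolimits_M\big(E_K(M)_\fm\big)^{W(M)}\quad\text{and}\quad\bigoplus\nolimits_M\big(E_k(M)_\fm\big)^{W(M)} .
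\]
Here $M$ runs over the conjugacy classes of Levi subgroups.
\end{lem}
\begin{proof}
The standard modules form a basis of $\cR_K(G)$. Parabolic induction takes a standard module to a sum of standard modules with conjugate exponent. So the part of $E_K(G)$ with unitary central character is the span of the tempered representations, modulo those induced from tempered representations of proper Levi subgroups. By Harish-Chandra's classification this quotient is a direct sum over conjugacy classes of discrete pairs $(L,\delta)$.

Suppose that the stabilizer $W_\delta\subset W(L)$ fixes more than $\fa_G$ in $\fa_L$. Then it lies in the Weyl group of a proper Levi subgroup, and by the commuting algebra theorem all summands of $i_L\delta$ are induced from there. Suppose instead that it fixes only $\fa_G$. Then the central character $\omega_\delta$ satisfies
\begin{equation}\label{eq:norm}
\omega_\delta(y)^{|W_\delta|}=\omega_\delta\Big(\prod\nolimits_{w\in W_\delta}wy\Big),\qquad\prod\nolimits_{w\in W_\delta}wy\in\Lambda\qquad(y\in\Lambda_L).
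\end{equation}
As $\ell\nmid|W_\delta|$, the character $\omega_\delta$ has $\ell'$-order on $\Lambda_L$ if and only if it does on $\Lambda$. Hence $\bigoplus_\fm E_K(G)_\fm$ is the quotient of $K[\cT(G)]$ by $\sum_{M\ne G}i_MK[\cT(M)]$. The same holds for every Levi subgroup.

Let the $j$th steps of the filtrations be spanned by the $i_MK[\cT(M)]$, respectively the $i_M\cR_k(M)$, with $\dim A_M\geq j$. The identity $i_M(\tau)=i_{wM}(w\tau)$ holds over $K$ by (R2), and therefore over $k$ by Proposition \ref{prop:trivial}. So induction maps the stated spaces onto the graded pieces.

Let $\dim A_M=j$ and compose $r_M$ with the projection to $E_R(M)$. By the geometric lemma this map kills the next step of the filtration. It kills the classes induced from Levi subgroups of the same split rank of the centre that are not conjugate to $M$, and it sends $i_M\tau$ to $\sum_{w\in W(M)}w\tau$. This proves injectivity.
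\end{proof}

\begin{thm}\label{thm:count}
Let $G$ be any connected reductive group over $F$, and assume Condition \ref{cond}. For every $\fm:\fz\to k$ and every generic $\sigma\in I$,
\[
\cT(G)_\fm^\sigma=\cT(G)_\fm^I\qquad\text{and}\qquad|\cT(G)_\fm^I|=|\Irr_k(G)_\fm| .
\]
In particular there is a bijection $\cT(G)^I\to\Irr_k(G)$ which is compatible with reduction of the characters of $\fz$.
\end{thm}
\begin{proof}
We first compute the action of any $\sigma\in I$ on \eqref{eq:sections}. Let $\gamma\in G^c$ normalize $U$. Write $\gamma=gu$, choosing $g$ of $\ell$-power order modulo $\ker\omega$. If $\Lambda$ acts on $\pi$ by $\omega$, then $g$ has $\ell$-power order on $\pi^U$ and $u$ has $\ell'$-order. So, for an integer $a$ close enough to $a(\sigma)$,
\begin{equation}\label{eq:adams}
\Theta_{\sigma v}(gue_U)=\Theta_v(g^aue_U).
\end{equation}
This holds for $v=\pi$, and by linearity for all $v\in\cR_K(G)_\fm$. Applying it to $Av$, we see that $\sigma$ maps $E_K(G)_{\fm,S(g^a)}$ to $E_K(G)_{\fm,S(g)}$. The same is true for each Levi subgroup $M$.

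Let $\sigma$ be generic and $w\in W(M)$. By Proposition \ref{prop:trivial}, $d$ maps $E_K(M)_\fm$ onto $E_k(M)_\fm$, and its kernel is a direct sum indexed by the nontrivial sections of $M$. The operator $\sigma w$ permutes these summands, and by Lemma \ref{lem:moved} it fixes no index. So it has trace zero on the kernel, and
\[
\tr\big(\sigma w\mid E_K(M)_\fm\big)=\tr\big(w\mid E_k(M)_\fm\big).
\]
Average over $w$ and sum over $M$. By Lemma \ref{lem:filtration},
\[
|\cT(G)^\sigma_\fm|=\tr\big(\sigma\mid K[\cT(G)_\fm]\big)=\dim\cR_k(G)_\fm=|\Irr_k(G)_\fm| .
\]

If $a(\sigma)=1$, then \eqref{eq:adams} and \eqref{eq:compact} show that $\sigma$ acts trivially on every $E_K(M)_\fm$. Its trace on $K[\cT(G)_\fm]$ is then the dimension, so it fixes $\cT(G)_\fm$ pointwise. Thus $I$ acts through a finite quotient of $\Z_\ell^\times$, and $\cT(G)_\fm^I=\cT(G)_\fm^{\sigma_0}$. For generic $\sigma$ this set is contained in $\cT(G)_\fm^\sigma$ and has the same cardinality.
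\end{proof}

We record a consequence: \emph{if $\ell$ is large, an element of $\cT(G)$ whose $I$-orbit has bounded size is $\ell$-rational.} Indeed, an element whose orbit has size $e$ is fixed by $\sigma_0^e$, which is generic as soon as $\ell-1>eh$.

\section{Structure theorem}

The index $[M:M^1\Lambda_M]$ is bounded. To see this, let $T$ be a maximal $F$-torus of $M$. The absolute Weyl group of $M$ and the Galois group generate a finite subgroup $\Gamma$ of $\mathrm{GL}(X^*(T))\cong\mathrm{GL}_n(\Z)$, which has bounded order. If $\chi\in X^*(T)$, then $\sum_{\gamma\in\Gamma}\gamma\chi$ extends to an $F$-rational character of $M$, and its restriction to $A_M$ is that of $|\Gamma|\chi$. So the index is at most $|\Gamma|^n$. From now on $\ell$ is large, and in particular prime to these indices.

\begin{lem}\label{lem:components}
Let $\fs$ be a Bernstein component of $G$.
\begin{enumerate}
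\item $\mu^\fs$ maps $(T_k^\fs\q W^\fs)_\natural$ onto $\cT(G)\cap\Irr_K(G)^\fs$.
\item If the $I$-orbit of $\fs$ has bounded size, then every element of $\cT(G)\cap\Irr_K(G)^\fs$ is $\ell$-rational.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\pi\subset i_L\delta$ be tempered. Let $(M,t)$, with $M\subset L$ standard, be the unitary part of the cuspidal support of $\delta$. By Theorem \ref{thm:sol}(2) for $L$, the stabilizer $W_t$ of $t$ in $N_L(M)/M$ has fixed space $\fa_L$. The central characters $\omega_t$ and $\omega_\delta$ agree on $\Lambda_L$. As in \eqref{eq:norm},
\begin{equation}\label{eq:norm2}
\omega_t(y)^{|W_t|}=\omega_\delta\Big(\prod\nolimits_{w\in W_t}wy\Big)\qquad(y\in\Lambda_M).
\end{equation}
So $\omega_t|_{\Lambda_M}$ has $\ell'$-order if and only if $\omega_\delta|_{\Lambda_L}$ does. With Theorem \ref{thm:sol}(1) this proves (1).

For $\pi\in\cT(G)$, all the $\sigma\pi$ have the same $L$ and the same $\omega_\delta|_{\Lambda_L}$. In the situation of (2) there are boundedly many possibilities for $M$, for the inertial class of $t$ and for $W_t$. By \eqref{eq:norm2} there are then boundedly many for $\omega_t|_{\Lambda_M}$. Each leaves at most $[M:M^1\Lambda_M]$ choices of $t$, and each $t$ carries at most $|W|$ tempered representations. So the orbit of $\pi$ has bounded size.
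\end{proof}

\begin{prop}\label{prop:indep}
For large $\ell$, the map $d:E_K(G)_\fm\to E_k(G)_\fm$ is injective on the span $Y$ of $\cT(G)^I_\fm$.
\end{prop}
\begin{proof}
We use the Euler--Poincar\'e pairing in the category of representations on which $\Lambda$ acts by $\omega$. By \cite[III.4]{ScSt},
\begin{equation}\label{eq:EP}
\mathrm{EP}(\pi',\pi)=\Theta_\pi(f_{\pi'})=\sum\nolimits_{\mathcal F}(-1)^{\dim\mathcal F}\big\langle\pi'^{\,U_{\mathcal F}}\otimes\epsilon_{\mathcal F},\,\pi^{U_{\mathcal F}}\big\rangle_{J_{\mathcal F}} .
\end{equation}
Here $\mathcal F$ runs over the $G$-orbits of facets in the reduced building, and $f_{\pi'}\in\cC$ is the Euler--Poincar\'e function. The group $U_{\mathcal F}$ is a sufficiently small congruence subgroup of the stabilizer $G_{\mathcal F}$, and $\epsilon_{\mathcal F}$ is the orientation character. The inner product is taken on the finite group $J_{\mathcal F}=G_{\mathcal F}/(U_{\mathcal F}\ker\omega)$.

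By Arthur's formula, proved in this generality in \cite{OpSo}, the pairing is positive definite on rational elliptic classes, and tempered representations attached to different discrete pairs are orthogonal. For summands of one $i_L\delta$ it is the elliptic pairing of two projective characters of the R-group, so it is bounded. Choose a basis $(\pi_i)$ of $Y$ inside $\cT(G)_\fm^I$. Its Gram matrix $P$ is integral and block diagonal, and the blocks are invertible, with bounded size and bounded entries. So there is a bounded integer $\Delta\geq1$ such that $\Delta P^{-1}$ is integral.

Since $\ell\nmid[G:G^1\Lambda]$, the $\ell$-part of $\gamma\in G^c$ is represented by a unique $g\in G^1$, which has $\ell$-power order. Fix a maximal torus $T$ over $\overline F$, and identify the $\ell$-power roots of unity in $\overline F$ with those in $K$. For $\chi\in X^*(T)$ put
\[
\eta_\chi(\gamma)=\sum\nolimits_{w\in W}\chi(wg'),\qquad g'\in T\text{ conjugate to }g .
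\]
This function is constant on sections. We claim that it is a virtual character of each $J_{\mathcal F}$. A nilpotent subgroup of $J_{\mathcal F}$ is the product of an $\ell$-group and an $\ell'$-group, and $\eta_\chi$ is inflated from the first factor. That factor lifts to a finite $\ell$-subgroup of $G^1$. Such a subgroup normalizes a maximal torus \cite[II.5.16]{SpSt}, and lies in it because $\ell\nmid|W|$. On it $\eta_\chi$ is a sum of linear characters. The claim follows from Brauer's characterization of characters.

Suppose that $d$ is not injective on $Y$. Its kernel is defined over $\Q$, so it contains some $v=\sum x_i\pi_i$ with coprime integers $x_i$. Fix $j$ and put
\[
\phi(\chi)=\Theta_v(\eta_\chi f_{\pi_j}).
\]
This is \eqref{eq:EP} with the character of $v^{U_{\mathcal F}}$ multiplied by $\eta_\chi$, so it is an integer. It depends only on $\chi$ modulo $\ell^e$, where $\ell^e$ kills the $\ell$-elements of all the $J_{\mathcal F}$. An element $\sigma\in I$ fixes the characters of the $\pi_i$ and sends $\eta_\chi$ to $\eta_{a(\sigma)\chi}$. Hence $\phi$ is constant on the orbits of $(\Z/\ell^e)^\times$ in $X^*(T)/\ell^e$. Every nonzero orbit has length divisible by $\ell-1$.

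On the other hand, on the groups $J_{\mathcal F}$,
\[
\sum\nolimits_{\chi\in X^*(T)/\ell^e}\eta_\chi=|W|\,\ell^{en}\,1_{S(1)} .
\]
By Proposition \ref{prop:trivial} the $S(1)$-component of $v$ is zero, so $\sum_\chi\phi(\chi)=0$. Therefore
\[
|W|\,\mathrm{EP}(\pi_j,v)=\phi(0)\equiv0\pmod{\ell-1}
\]
for all $j$. Multiplying by $\Delta P^{-1}$, we find that $\ell-1$ divides every $|W|\Delta x_i$, and hence divides $|W|\Delta$. This is false for large $\ell$.
\end{proof}

\begin{thm}\label{thm:main}
For each $n$ there is a constant $C(n)$ with the following property. Let $G$ be a connected reductive group of absolute rank $n$ over a non-archimedean local field of residual characteristic $p$, and let $\ell\neq p$ be a prime greater than $C(n)$. Put
\[
\Xi=\bigsqcup_{\fs\ \ell\text{\rm-rational}}(T^\fs_k\q W^\fs)_\natural .
\]
\begin{enumerate}
\item The representations $\mu^\fs(\xi)$, for $\xi\in\Xi$, are tempered and integral. They are precisely the elements of $\cT(G)^I$.
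\item Their reductions modulo $\ell$ form a $\Q$-basis of the rational Grothendieck group of smooth $\overline{\mathbb F}_\ell$-representations of $G$ of finite length.
\item There is a bijection $\bar\mu:\Xi\to\Irr_{\overline{\mathbb F}_\ell}(G)$ such that $\bar\mu(\xi)$ is a constituent of the reduction of $\mu^\fs(\xi)$.
\end{enumerate}
\end{thm}
\begin{proof}
An $\ell$-rational representation lies in an $\ell$-rational component. So (1) follows from Lemma \ref{lem:components}.

For (2), fix $\fm$ and let $v$ be a nonzero element of $K[\cT(G)^I_\fm]$. Let $(v_M)_M$ be its leading term for the filtration of Lemma \ref{lem:filtration}. Each $v_M$ is supported on Bernstein components of $M$ that lie over $\ell$-rational components of $G$. The $I$-orbit of such a component has at most $|W|$ elements. By Lemmas \ref{lem:filtration} and \ref{lem:components}(2) for $M$, the class $v_M$ lies in the span of $\cT(M)^I$. By Proposition \ref{prop:indep} some $dv_M$ is nonzero, so $dv\ne0$.

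Thus the decomposition matrix with rows $\cT(G)_\fm^I$ and columns $\Irr_k(G)_\fm$ has independent rows. It is square by Theorem \ref{thm:count}, which proves (2). For (3), choose for each $\fm$ a nonzero term in the expansion of its determinant.
\end{proof}

\section{Langlands parameters and L-packets}
\label{sec:L}

Let $G$ be split, with dual group $G^\vee$ over $K$ and maximal torus $T^\vee\subset G^\vee$. A principal series component is given by a homomorphism $c^\fs$ from the units of $F$ to $T^\vee$, as in \cite[\S 3]{ABPS1}. It is $\ell$-rational if $c^\fs$ has order prime to $\ell$. In particular the Iwahori-spherical component contributes $T^\vee(k)\q W$ to $\Irr_k(G)$. As the example of $\mathrm{GL}_2$ shows, this contribution can include cuspidal representations.

By \cite{Lus,Sol2}, the irreducible unipotent $K$-representations $\pi(t,x,\rho)$ of $G$ correspond to $G^\vee$-conjugacy classes of triples. Here $t\in G^\vee$ is semisimple, $x$ is unipotent and commutes with $t$, and $\rho$ is an irreducible representation of $\pi_0(Z_{G^\vee}(t,x)/Z(G^\vee))$. The correspondence respects temperedness, square-integrability, central characters and parabolic induction. We call an irreducible $k$-representation \emph{unipotent} if it occurs in the reduction of an integral unipotent representation.

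\begin{cor}
Let $G$ be split and let $\ell\neq p$ be large. The irreducible unipotent $k$-representations of $G$ are in bijection with the classes of triples $(t,x,\rho)$ in which $t$ has finite order prime to $\ell$. The representation attached to $(t,x,\rho)$ occurs in the reduction of $\pi(t,x,\rho)$.
\end{cor}
\begin{proof}
Lanard \cite{Lan} decomposes the depth zero category over $K$ according to tame inertial parameters, using Deligne--Lusztig series. The trivial parameter gives the unipotent representations. He shows that the factors whose parameter has $\ell$-power image together come from a direct factor of the category over $O$. The bijection of Theorem \ref{thm:main}(3) respects this factor. So it suffices to show that the elements of $\cT(G)^I$ in it are the $\pi(t,x,\rho)$ with $t$ of $\ell'$-order.

If $\pi$ lies in this factor, the inertial parameter of $\sigma_0\pi$ is the $a(\sigma_0)$th power of that of $\pi$. By the last step in the proof of Lemma \ref{lem:moved}, applied in $G^\vee$, an $\ell$-rational $\pi$ has trivial inertial parameter. Conversely, $I$ permutes the unipotent Bernstein components, whose number is bounded. By Lemma \ref{lem:components}(2), all unipotent elements of $\cT(G)$ are $\ell$-rational.

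Finally, let $\pi(t,x,\rho)\subset i_L\delta$ be tempered, so that $(t,x)$ is discrete in $L^\vee$. The character $\omega_\delta|_{\Lambda_L}$ is the image of $t$ in $L^\vee/L^\vee_{\rm der}$. A bounded power of $t$ is central in $L^\vee$, and the centre of $L^\vee_{\rm der}$ has bounded order. Hence $\pi(t,x,\rho)\in\cT(G)$ if and only if $t$ has $\ell'$-order.
\end{proof}

Now let $F$ have characteristic zero, and let $G$ be $\mathrm{Sp}_{2n}(F)$ or the split group $\mathrm{SO}_{2n+1}(F)$. Arthur \cite{Art} parametrizes the irreducible tempered representations $\pi(\varphi,\rho)$ by conjugacy classes of pairs. Here $\varphi:\mathbf W_F\times\mathrm{SL}_2\to G^\vee$ is bounded on the Weil group $\mathbf W_F$, and $\rho$ is a character of $\pi_0(Z_{G^\vee}(\varphi)/Z(G^\vee))$. We call $\varphi$ \emph{$\ell$-regular} if $\varphi(\mathbf W_F)$ is finite of order prime to $\ell$.

\begin{cor}
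Let $G$ be as above, with $p$ arbitrary, and let $\ell\neq p$ be large. There is a bijection
\[
\{(\varphi,\rho):\varphi\text{ is }\ell\text{-regular}\}\big/G^\vee\;\longrightarrow\;\Irr_k(G)
\]
which sends $(\varphi,\rho)$ to a constituent of the reduction of $\pi(\varphi,\rho)$. These reductions form a basis of the rational Grothendieck group.
\end{cor}
\begin{proof}
By Theorem \ref{thm:main} it suffices to show that $\cT(G)^I$ is the union of the L-packets with $\ell$-regular parameter. The parameter of a summand of $i_L\delta$ is that of $\delta$, and $\omega_\delta|_{A_L}$ is given by the determinants of its general linear components. So $\varphi(\mathbf W_F)$ is finite if $\pi(\varphi,\rho)\in\cT(G)$, and $\pi(\varphi,\rho)\in\cT(G)$ if $\varphi$ is $\ell$-regular.

The semisimplified correspondence commutes with the automorphisms of $\C$ that fix $\sqrt q$ \cite[Proposition 7.11]{DHKM2}, and a bounded parameter is determined by its semisimplification. Hence, if $\pi\in\cT(G)$ has parameter $\varphi$, then $\sigma\pi$ has parameter $\sigma\varphi$.

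If $\pi$ is $\ell$-rational, the character of $\varphi|_{\mathbf W_F}$ in the standard representation is fixed by $I$. An element of order $\ell$ in the image would then have $\ell-1>2n+1$ distinct eigenvalues. So $\varphi$ is $\ell$-regular.

Conversely, let $\varphi$ be $\ell$-regular. Then $\varphi$ and $\sigma\varphi$ are equivalent in the standard representation, hence conjugate in $G^\vee$. So $I$ preserves the L-packet of $\varphi$, which has at most $4^n$ elements. By the remark after Theorem \ref{thm:count}, each of them is $\ell$-rational.
\end{proof}

\end{document}
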